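\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Infinite time blow-up in all dimensions]{Infinite time blow-up for the critical fractional heat equation in all dimensions: existence, location and rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions of $u_t=-(-\Delta)^su+u^{\frac{n+2s}{n-2s}}$ in a smooth bounded domain with Dirichlet condition, in the whole range $0<s\le1$, $n>2s$. Let $\rho(q)$ be the least eigenvalue of the Green--Robin matrix of distinct points $q_1,\dots,q_k$. A solution forming one bubble at each $q_j$ as $t\to+\infty$ exists if $\rho(q)>0$, and also if $\rho(q)=0$ and $\nabla\rho(q)\ne0$. No such solution exists if $\rho(q)<0$. In star-shaped domains the condition $\rho(q)\ge0$ is necessary and sufficient. When $\rho(q)>0$ we find the blow-up rate of every such solution. It is a power of $t$ for $n>4s$, exponential in $\sqrt t$ for $n=4s$, and exponential in $t$ for $n<4s$.
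\end{abstract}
\maketitle

\section{Introduction}
Let $0<s\le 1$, $n>2s$, and let $\Omega\subset\R^n$ be a bounded domain with smooth boundary. This paper is about the long time behavior of nonnegative solutions of
\begin{equation}\label{main}
\begin{cases}
u_t=-(-\Delta)^su+u^p&\text{in }\Omega\times(0,\infty),\\
u=0&\text{in }(\R^n\setminus\Omega)\times(0,\infty),\\
u(\cdot,0)=u_0&\text{in }\R^n,
\end{cases}
\qquad p=\frac{n+2s}{n-2s}.
\end{equation}
Here $(-\Delta)^s$ is the Fourier multiplier with symbol $|\cdot|^{2s}$. Initial data are bounded and belong to $H^s_0(\Omega)$, the space of functions in $H^s(\R^n)$ that vanish outside $\Omega$. A solution is global if it is bounded on every finite time interval. Along solutions, the energy
$$E(u)=\frac12\int_{\R^n}|(-\Delta)^{\frac s2}u|^2-\frac1{p+1}\int_\Omega|u|^{p+1}$$
satisfies $\frac d{dt}E(u)=-\int u_t^2$. Put $m=\frac{n-2s}2$. The stationary equation in $\R^n$ is solved by the bubbles
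$$U_{\mu,\xi}(x)=\mu^{-m}U\Big(\frac{x-\xi}\mu\Big),\qquad U(y)=\alpha_{n,s}(1+|y|^2)^{-m}.$$

\begin{definition}\label{def}
Let $q=(q_1,\dots,q_k)$ be distinct points of $\Omega$. A global solution $u\ge0$ of \eqref{main} \emph{bubbles at $q$} if there are $\mu_j(t)\to0$ and $\xi_j(t)\to q_j$ such that
$$\Big\|u(\cdot,t)-\sum_{j=1}^kU_{\mu_j(t),\xi_j(t)}\Big\|_{L^{p+1}(\Omega)}\to0\quad\text{as }t\to+\infty.$$
\end{definition}

No relation between the scales $\mu_j$ is assumed. Such a solution blows up exactly at $q_1,\dots,q_k$; see Lemma \ref{l:bubbling}.

Let $\Gamma(x)=\alpha_{n,s}|x|^{-2m}$ and $c_0=\int_{\R^n}U^p$, so that $(-\Delta)^s\Gamma=c_0\delta_0$. Write the Dirichlet Green's function of $\Omega$, with the same normalization, as $G(x,y)=\Gamma(x-y)-H(x,y)$. Define the $k\times k$ matrix $\cG(q)$ by
\begin{equation}\label{matrix}
\cG(q)_{jj}=H(q_j,q_j),\qquad \cG(q)_{ij}=-G(q_i,q_j)\quad(i\ne j),
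\end{equation}
and let $\rho(q)$ be its least eigenvalue. By the Perron--Frobenius theorem, $\rho(q)$ is simple and has a positive eigenvector. In particular $\rho$ is smooth.

For $s=1$, Galaktionov and King \cite{GK} found the blow-up rates of radial solutions in a ball. Cort\'azar, del Pino and Musso \cite{CDM} constructed solutions bubbling at $q$ when $s=1$, $n\ge5$ and $\rho(q)>0$, and gave formal reasons for the last condition. Musso, Sire, Wei, Zheng and Zhou \cite{MSWZZ} extended this construction to $0<s<1$, $n>4s$. For $s=1$ and $n=3$, Ageno and del Pino \cite{AD} obtained a single bubble at any point with $3\gamma(q)<\lambda_1$, in the notation introduced below. This restriction excludes points near the boundary, and they list the nonradial problem for $n=4$ as open. For constructions in the whole space we refer to \cite{CWWY,DMW,WZZ}. All these constructions use inner--outer gluing. Recently Kim and Merle \cite{KM} classified non-colliding multi-bubble dynamics in $\R^n$, for $s=1$ and $n\ge7$, under nondegeneracy conditions on the configuration. Their solutions change sign, and they include a case with a singular interaction matrix.

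Our first result removes the restriction on the dimension, weakens the condition on $q$, and gives a converse.

\begin{theorem}\label{t1}
Let $0<s\le1$, $n>2s$, and let $q_1,\dots,q_k$ be distinct points of $\Omega$.
\begin{itemize}
\item[(i)] If $\rho(q)>0$, or if $\rho(q)=0$ and $\nabla\rho(q)\neq0$, there is an initial datum, positive and smooth in $\Omega$, whose solution bubbles at $q$.
\item[(ii)] If some solution bubbles at $q$, then $\rho(q)\ge0$.
\item[(iii)] If $\Omega$ is star-shaped, a solution bubbling at $q$ exists if and only if $\cG(q)$ is positive semidefinite.
\end{itemize}
\end{theorem}

To state the rates, let $A$ be the Dirichlet realization of $(-\Delta)^s$ in $L^2(\Omega)$, with eigenvalues $\lambda_l$ and orthonormal eigenfunctions $\phi_l$. For $n<4s$ we have $G(\cdot,y)\in L^2$, and the Green's function of $A-\gamma$, $0\le\gamma<\lambda_1$, is
\begin{equation}\label{Ggamma}
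G_\gamma(x,y)=G(x,y)+c_0\sum_{l\ge1}\frac{\gamma\,\phi_l(x)\phi_l(y)}{\lambda_l(\lambda_l-\gamma)}=:\Gamma(x-y)-H_\gamma(x,y).
\end{equation}
Form $\cG_\gamma(q)$ from $G_\gamma,H_\gamma$ as in \eqref{matrix}. By the Neumann series its entries decrease strictly with $\gamma$, and by \eqref{Ggamma} they tend to $-\infty$ as $\gamma\uparrow\lambda_1$. So if $\rho(q)\ge0$, there is a unique $\gamma(q)\in[0,\lambda_1)$ at which the least eigenvalue of $\cG_\gamma(q)$ vanishes. For $n\ge4s$ we set $\gamma(q)=0$, $H_0=H$, $\cG_0=\cG$. Finally let
$$Z(y)=\frac{|y|^2-1}{|y|^2+1}U(y),\qquad d_0=\int_{\R^n}Z^2\ \ (n>4s),\qquad d_0=\frac{\alpha_{n,s}^2|S^{n-1}|}{s}\ \ (n=4s).$$

\begin{theorem}\label{t2}
Let $0<s\le1$, $n>2s$, $\rho(q)>0$, and let $u$ be any solution bubbling at $q$. Then, as $t\to+\infty$, uniformly in $\Omega$,
\begin{equation}\label{profile}
u=\sum_{j=1}^k\Big(U_{\mu_j,\xi_j}-\mu_j^mH_{\gamma(q)}(\cdot,q_j)\Big)+o(1)\sum_{j=1}^kU_{\mu_j,\xi_j}.
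\end{equation}
The scales behave as follows.
\begin{itemize}
\item[(a)] If $n>4s$, then $\mu_j=(b_j+o(1))t^{-\frac1{n-4s}}$, where $b$ is the unique positive solution of
$$b_j^{2m}H(q_j,q_j)-\sum_{i\ne j}(b_ib_j)^mG(q_i,q_j)=\frac{m\,d_0}{(n-4s)c_0}\,b_j^{2s},\qquad j=1,\dots,k.$$
\item[(b)] If $n=4s$, then $\log\mu_j^{-m}=(1+o(1))\sqrt{2c_0\rho(q)t/d_0}$.
\item[(c)] If $2s<n<4s$, then $\log\mu_j^{-m}=(\gamma(q)+o(1))t$.
\end{itemize}
In {\rm(b)} and {\rm(c)} the direction of $(\mu_1^m,\dots,\mu_k^m)$ converges to that of the positive eigenvector of $\cG_{\gamma(q)}(q)$.
\end{theorem}

For $s=1$ these theorems answer the four-dimensional question of \cite{AD}. In dimension three they remove the condition $3\gamma(q)<\lambda_1$ and allow any number of bubbles. At the center of the unit ball they give $\log\|u\|_\infty\sim2\sqrt t$ for $n=4$ and $\log\|u\|_\infty\sim\pi^2t/4$ for $n=3$, in agreement with \cite{GK}.

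Some questions are left open. In domains that are not star-shaped, we do not decide the case $\rho(q)=0$, $\nabla\rho(q)=0$. We do not compute the rate when $\rho(q)=0$. Where they apply, the constructions in \cite{AD,CDM,MSWZZ} also give codimension $k$ stability and a finer bound on the remainder near the centers; we do not address these points.

The proof uses modulation and energy estimates, in the spirit of \cite{CMR,KM}, and no gluing. It has four steps.

\smallskip
\noindent{\bf Step 1. The approximation.} We write $u$ as a sum of projected bubbles plus a remainder $w$. As in the elliptic theory of Bahri, Li and Rey \cite{BLR}, the excess energy $\cE=E(u)-kE(U)$ is, at main order, a quadratic form in $(\mu_1^m,\dots,\mu_k^m)$ and $w$. See Section 2.

\smallskip
\noindent{\bf Step 2. An almost monotone quotient.} For $n\le4s$ we have $Z\notin L^2$, and the equation for $\mu_j$ is nonlocal in time. We never solve it. Instead we define a size $\ell$ of the solution from its $L^2$ geometry, and show that $2\cE/\ell^2$ decreases except near finitely many profiles. This is a nonlinear version of the Dirichlet quotient \cite{FS}; compare also \cite{KMP}. See Section 3.

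\smallskip
\noindent{\bf Step 3. Prescribing the points.} An inequality of \L ojasiewicz type bounds the length of the curve $(\mu(t),\xi(t))$. A topological shooting argument, of the kind used in \cite{CMM}, then controls the $k$ unstable modes and the limit points together. See Section 4.

\smallskip
\noindent{\bf Step 4. Positivity.} The convexity of $u^p$ gives a one-sided differential inequality for each bubble, whatever the ratios of the scales. It excludes $\rho(q)<0$, and all the profiles of Step 2 but one. See Section 5. The theorems are proved in Section 6.

\section{Construction of the approximation}
\subsection{Setting up the problem.}
We write $\|v\|=\|(-\Delta)^{s/2}v\|_{L^2(\R^n)}$, $\|v\|_b=\|v\|_{L^b(\Omega)}$, $\|v\|_*=\|v\|_{(p+1)/p}$ and $\la v,v'\ra=\int_{\R^n}vv'$. Functions on $\Omega$ are extended by zero. Let $\delta(x)=\operatorname{dist}(x,\R^n\setminus\Omega)$. We use the estimates
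\begin{equation}\label{green}
G(x,y)\simeq|x-y|^{-2m}\min\Big\{1,\frac{\delta(x)^s}{|x-y|^s}\Big\}\min\Big\{1,\frac{\delta(y)^s}{|x-y|^s}\Big\},\qquad\phi_1\simeq\delta^s,
\end{equation}
see \cite{CKS,Zhao}. The function $H$ is smooth in $\Omega\times\Omega$. For $y$ in a compact subset of $\Omega$, $H(\cdot,y)$ and $\nabla_yH(\cdot,y)$ are bounded, by the maximum principle. The kernel of $\exp(-tA)$ is bounded by the free heat kernel, hence by
\begin{equation}\label{heat}
C\min\{t^{-\frac n{2s}},\,t|x-y|^{-n-2s}\}.
\end{equation}
By standard semigroup theory, solutions are continuous in $H^s_0$, are $C^1$ in $L^2$ for $t>0$, depend continuously on $u_0\in H_0^s\cap L^\infty$, and exist as long as they stay bounded. For a solution we put
$$f=-u_t=Au-u^p,\qquad\cE=E(u)-kE_0,\qquad\text{so that}\quad\dot\cE=-\|f\|_2^2,$$
where $E_0$ is the energy of $U$ in $\R^n$.

Fix $q$, and balls $B_j$ centered at $q_j$ whose doubles are disjoint and contained in $\Omega$. For small $\mu_j>0$, for $\xi_j$ near $q_j$, and for a function $V$ on $\R^n$, set
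$$\Lambda_j=\mu_j^m,\qquad r_j=(\mu_j^2+|x-\xi_j|^2)^{\frac12},\qquad V_j=\mu_j^{-m}V\Big(\frac{x-\xi_j}{\mu_j}\Big),$$
$$[v,V]_j=\mu_j^{-2s}\la v,V_j\ra=\int_{\R^n}\mu_j^mv(\xi_j+\mu_jy)V(y)\,dy.$$
Thus $U_j=\alpha_{n,s}\Lambda_jr_j^{-2m}$ and $Z_j=\Lambda_j\partial_{\Lambda_j}U_j$. Scaling gives $\int U^pZ=0$ and $p\int U^{p-1}Z=c_0$.

Let $PV=A^{-1}((-\Delta)^sV)$. Then $V-PV$ is $s$-harmonic in $\Omega$, so it is bounded by $\sup_{\R^n\setminus\Omega}|V|$. From this and \eqref{green} we get
\begin{gather}
U_j-PU_j=\Lambda_j\big(H(\cdot,\xi_j)+O(\mu_j^2)\big),\qquad Z_j-PZ_j=\Lambda_j\big(H(\cdot,\xi_j)+O(\mu_j^2)\big),\label{proj}\\
PU_j\simeq\delta^sU_j,\qquad|PZ_j|\le p\,PU_j,\qquad A^{-1}r_j^{-b}\lesssim\delta^sr_j^{2s-b}\quad(2s<b<n).\label{proj2}
\end{gather}
We consider functions
$$u=W+w\ge0,\qquad W=\sum_jPU_j,\qquad D:=|\Lambda|+\|w\|,$$
with $D+|\xi-q|$ small. The symbol $o(1)$ refers to the limit $D+|\xi-q|\to0$. By $\kappa$ we denote a small positive constant depending on $n,s$, with $\kappa<\min\{1,s/m\}$. It may be decreased within this section and is fixed afterwards. We often use that $\|U_j\|_b$ is bounded by a positive power of $\Lambda_j$ when $0<b<p+1$.

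\subsection{The error of the approximation.}
Define
$$\cL(v,v')=\la(-\Delta)^{\frac s2}v,(-\Delta)^{\frac s2}v'\ra-p\sum_j\int U_j^{p-1}vv',\qquad N_j=u^p-U_j^p-pU_j^{p-1}(u-U_j).$$
By convexity, $N_j\ge0$.

\begin{lemma}\label{l:error}
For $v\in H_0^s(\Omega)$ we have
\begin{gather}
\Big\|u^p-\sum_jU_j^p\Big\|_1\lesssim D^{1+\kappa},\qquad E'(u)v=\cL(w,v)+O(D^{1+\kappa}\|v\|),\label{grad}\\
E'(u)PZ_j=c_0\Lambda_j(\cG(\xi)\Lambda)_j+O\Big(D^{2+\kappa}+\int U_j^{p-1}w^2\Big),\label{gradZ}\\
2\cE=c_0\,\Lambda\cdot\cG(\xi)\Lambda+\cL(w,w)+O(D^{2+\kappa}).\label{energy}
\end{gather}
\end{lemma}
\begin{proof}
We have $|W-U_j|\lesssim|\Lambda|$ in $B_j$, and $U_j\lesssim\Lambda_j$ outside $B_j$. Hence
$$\Big\|W^p-\sum U_j^p\Big\|_*\lesssim|\Lambda|^{1+\kappa},\qquad\Big\|W^{p-1}-\sum U_j^{p-1}\Big\|_{\frac n{2s}}+\|W^{p-1}\|_*\lesssim|\Lambda|^\kappa.$$
Also $\|u^p-W^p-pW^{p-1}w\|_*\lesssim\|w\|^{\min\{2,p\}}$. Since $AW=\sum U_j^p$, this proves \eqref{grad}.

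Next, $APZ_j=pU_j^{p-1}Z_j$ and $\int_{\R^n}U_j^pZ_j=0$, so
$$-E'(u)PZ_j=\int_{B_j}N_jZ_j+\int_\Omega u^p\,(PZ_j-1_{B_j}Z_j)+O(D^{p+1}).$$
We have $N_j|Z_j|\lesssim U_j^{p-1}(u-U_j)^2$, with the additional term $U_j|u-U_j|^p$ if $p>2$. In $B_j$, $|u-U_j|\le|w|+C|\Lambda|$. So the first integral is bounded by the error term in \eqref{gradZ}. By \eqref{proj},
$$PZ_j-1_{B_j}Z_j=\Lambda_j\big(1_{\Omega\setminus B_j}\Gamma(\cdot-\xi_j)-H(\cdot,\xi_j)+O(\mu_j^2)\big)\quad\text{in }\Omega.$$
By \eqref{grad} we may then replace $u^p$ by $c_0\sum\Lambda_i\delta_{\xi_i}$ in the second integral, at the cost $O(D^{2+\kappa})$. This gives \eqref{gradZ}.

Apply \eqref{gradZ} with $w=0$ and integrate along the segment from $0$ to $\Lambda$. Since $E(W)\to kE_0$ as $\Lambda\to0$, we get \eqref{energy} for $u=W$. The general case follows by integrating \eqref{grad}, with $v=w$, along the segment from $W$ to $u$.
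\end{proof}

\subsection{The linearized operator and the choice of the parameters.}
Let $L=(-\Delta)^s-pU^{p-1}$. Its quadratic form on $\dot H^s(\R^n)$ has Morse index one, and its kernel is spanned by $Z^0=Z$ and $Z^l=\partial_lU$, $1\le l\le n$; see \cite{CFW,DDS}. Let $Y>0$ be the $L^2$ ground state, $LY=-\lambda_0Y$ with $\lambda_0>0$. On $\{\la v,Y\ra=0\}$ the form is nonnegative and vanishes only on the kernel. Moreover $\la Y,Z^l\ra=0$ and
\begin{equation}\label{Ydecay}
Y+(1+|y|)|\nabla Y|\lesssim U^p.
\end{equation}
Indeed, the kernel of $((-\Delta)^s+\lambda_0)^{-1}$ is integrable and is $O(|y|^{-n-2s})$ at infinity \cite[Appendix C]{FLS}. By iteration, a bounded solution of $(L+\lambda_0)v=O(U^p)$ is $O(U^p)$. We apply this to $Y$, then to $\nabla Y$, then to $y\cdot\nabla Y$.

Fix a radial function $0\le\chi\in C_c^\infty(\R^n)$, $\chi\not\equiv0$.

\begin{lemma}\label{l:linear}
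For $v\in H_0^s(\Omega)$,
\begin{gather}
\cL(v,PY_j)=-\lambda_0[v,Y]_j+O(|\Lambda|^\kappa\|v\|),\label{LY}\\
\cL(v,v)\ge c\|v\|^2-C\sum_j[v,Y]_j^2-C\sum_{j,l}[v,\chi Z^l]_j^2.\label{coer}
\end{gather}
\end{lemma}
\begin{proof}
Estimate \eqref{LY} follows from the equation for $Y$, because $\|U_j^{p-1}(Y_j-PY_j)\|_*$ and $\|U_i^{p-1}PY_j\|_*$, $i\ne j$, are $O(|\Lambda|^\kappa)$ by \eqref{Ydecay}.

If \eqref{coer} fails, there is a sequence with $\Lambda\to0$, $\|v\|=1$, $\cL(v,v)\le o(1)$, and all the brackets tending to zero. Along a subsequence, $\mu_j^mv(\xi_j+\mu_j\cdot)\rightharpoonup v^j$ in $\dot H^s$. Different rescalings are asymptotically orthogonal, so $\sum\|v^j\|^2\le1$. The embedding of $\dot H^s$ in $L^2(U^{p-1}dy)$ is compact, so
$$\Big(1-\sum\|v^j\|^2\Big)+\sum\la Lv^j,v^j\ra\le0.$$
As $\la v^j,Y\ra=0$, each $v^j$ lies in the kernel of $L$. As $\la v^j,\chi Z^l\ra=0$, it vanishes. The inequality now reads $1\le0$.
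\end{proof}

The matrix $\int\chi Z^lZ^{l'}$ is diagonal and positive. Suppose $u$ is $\ve$-close in $L^{p+1}$ to a sum of bubbles, with $\ve$ small. By the implicit function theorem, we can change $\mu_j$ and $\xi_j$ by $O(\ve+|\Lambda|^2)\mu_j$, in a unique way, so that
\begin{equation}\label{orth}
[u-U_j,\chi Z^l]_j=0,\qquad 1\le j\le k,\quad0\le l\le n.
\end{equation}
From now on $(\mu,\xi)$ is the function of $u$ defined by \eqref{orth}. It is $C^1$ along solutions. The unstable modes are
$$a_j=\mu_j^{-2s}\la u,PY_j\ra-\la U,Y\ra.$$
Since $\int U_j^p|W-U_j|\lesssim D^2$ and $\mu_j^{-2s}|Y_j-PY_j|\lesssim\Lambda_j^p$,
\begin{equation}\label{worth}
[w,\chi Z^l]_j=O(D^2),\qquad[w,Y]_j=a_j+O(D^2).
\end{equation}

\begin{lemma}\label{l:mod}
Let $X=\sum_jPZ_j+w$. Along a solution,
\begin{gather}
|\dot\mu_j|+|\dot\xi_j|\lesssim\min\{\mu_j^{1-s}\|f\|_2,\ \mu_j^{1-2s}D\},\label{speed}\\
\mu_j^{2s}\dot a_j=\lambda_0a_j+O(D^{1+\kappa}),\label{unst}\\
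\|w-A^{-1}f\|\lesssim D^\kappa(D+\|f\|_2),\label{wf}\\
|\la f,PZ_j\ra-c_0\Lambda_j(\cG(\xi)\Lambda)_j|+|\la f,X\ra-2\cE|\lesssim D^{1+\kappa}(D+\|f\|_2).\label{euler}
\end{gather}
\end{lemma}
\begin{proof}
Differentiating \eqref{orth} gives $|\dot\mu_j|+|\dot\xi_j|\lesssim\mu_j\sum_l|[f,\chi Z^l]_j|$. The Cauchy--Schwarz inequality and \eqref{grad} give the two bounds in \eqref{speed}.

Next,
$$\dot a_j=-\mu_j^{-2s}E'(u)PY_j+\la u,\partial_t(\mu_j^{-2s}PY_j)\ra.$$
The first term is $\mu_j^{-2s}(\lambda_0a_j+O(D^{1+\kappa}))$ by \eqref{grad}, \eqref{LY} and \eqref{worth}. We have $\la U_j,\partial_t(\mu_j^{-2s}Y_j)\ra=-\mu_j^{-2s}\la\partial_tU_j,Y_j\ra=0$. So the second term is $O(\mu_j^{-2s}D^2)$ by \eqref{Ydecay} and \eqref{speed}. This proves \eqref{unst}.

Let $w_1=A^{-1}f$. Since $G\le\Gamma$, we have $\|w_1\|_b\lesssim\|f\|_2$ for some $b>p+1$. Hence $\|U_j^{p-1}w_1\|_*\lesssim D^\kappa\|f\|_2$. Call $\mathcal R$ the right side of \eqref{wf}. By \eqref{grad} and \eqref{worth}, the function $w_2=w-w_1$ satisfies $|\cL(w_2,v)|\lesssim\mathcal R\|v\|$ and $[w_2,\chi Z^l]_j=O(\mathcal R)$. By \eqref{LY}, $[w_2,Y]_j=O(\mathcal R+D^\kappa\|w_2\|)$. Now \eqref{coer} gives \eqref{wf}.

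It follows that $\int U_j^{p-1}w^2\lesssim\|w\|\,\|U_j^{p-1}w\|_*\lesssim D\mathcal R$. With Lemma \ref{l:error} this gives \eqref{euler}.
\end{proof}

\subsection{A pointwise bound.}
The next lemma is a standard $\ve$-regularity statement, proved by a doubling argument as in \cite{PQS}.

\begin{lemma}\label{l:eps}
For each $M$ there are $\ve_1,C>0$ with the following property. If a bounded solution $u\ge0$ satisfies $\|u\|_{p+1}\le M$ and $\|u\|_{L^{p+1}(B_r(x))}\le\ve_1$ on $[t-r^{2s},t]$, then $u(x,t)\le Cr^{-m}$.
\end{lemma}
\begin{proof}
Suppose $u(x,t)>Cr^{-m}$ with $C$ large. To a point $(x',t')$ attach the cylinder $B_{r'}(x')\times[t'-r'^{2s},t']$, where $r'=u(x',t')^{-1/m}$. Starting from $(x,t)$, move to a point of the attached cylinder where $u$ is more than twice as large, as long as there is one. The radii decrease geometrically, so the cylinders stay in $B_r(x)\times[t-r^{2s},t]$. The process stops because $u$ is bounded. After rescaling at the last point, $u(0,0)=1$ and $u\le2$ in $B_1(0)\times[-1,0]$. Duhamel's formula on $[-h,0]$ and \eqref{heat} give
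$$1\lesssim h^{-\frac m{2s}}\ve_1+hM+h+h^2M^p.$$
This is false if we choose first $h$ and then $\ve_1$ small.
\end{proof}

\begin{lemma}\label{l:bubbling}
Let $u$ bubble at $q$. Then $D\to0$ and $\cE(t)=\int_t^\infty\|f\|_2^2>0$. For large $t$ we have $u\lesssim r^{-m}$ in $\Omega$, where $r=\min_jr_j$, and for large $t'\le t$,
\begin{equation}\label{rslow}
|r_j(x,t)^s-r_j(x,t')^s|\lesssim\cE(t')^{\frac12}|t-t'|^{\frac12}.
\end{equation}
\end{lemma}
\begin{proof}
Since $\|w\|_{p+1}\to0$, we have $\cE=\frac12\|w\|^2+o(1)$. So $\cE$ is bounded below, and $\|f\|_2\to0$ along a sequence of times. Along it, $\|w\|^2=\int(u^p-\sum U_j^p+f)w\to0$. By monotonicity $\cE\to0$, and then $D\to0$. We have $\cE>0$ because $u$ is not eventually stationary.

By \eqref{speed}, $|\partial_tr_j^s|\lesssim\|f\|_2$, which gives \eqref{rslow}. Hence, for small $\eta$ and $r=r(x,t)$, the $L^{p+1}$ norm of $u$ on $B_{\eta r}(x)$ is $O(\eta^m)+o(1)$ during the interval $[t-(\eta r)^{2s},t]$. Lemma \ref{l:eps} gives $u\lesssim r^{-m}$.
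\end{proof}

\section{The reduced problem}
In this section $\rho(q)\ge0$, $\cG=\cG(q)$ and $\beta=\max\{1,m/s\}$.

\subsection{The limit functional.}
For $v=(e,\psi)\in[0,\infty)^k\times H_0^s(\Omega)$ put
$$\hat v=\sum_je_jG(\cdot,q_j)+\psi,\qquad Q(v)=c_0\,e\cdot\cG e+\|\psi\|^2,$$
$$\cM(v)=\|\hat v\|_2\quad(n<4s),\qquad\cM(v)=\Big(\sum_je_j^{2/\beta}\Big)^{\beta/2}\quad(n\ge4s).$$
The map $v\mapsto\hat v$ is injective, since $G(\cdot,q_j)$ is not in $L^{p+1}$ near $q_j$. For $n<4s$, $Q$ is the quadratic form of an operator with point interactions; compare \cite{Teta}. Let $\Sigma=\{\cM=1\}$. The sublevel sets of $Q$ in $\Sigma$ are bounded and weakly compact.

We call $v\in\Sigma$ \emph{critical} if $\hat v\ge0$ and, with $c=Q(v)$ and $J=\{j:e_j>0\}$,
\begin{equation}\label{crit}
\begin{aligned}
&A\psi=c\,\hat v,&&c_0(\cG e)_j=c\,\la\hat v,G(\cdot,q_j)\ra\ \text{ for }j\in J&&(n<4s),\\
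&\psi=0,&&c_0(\cG e)_j=c\,e_j^{2/\beta-1}\ \text{ for }j\in J&&(n\ge4s).
\end{aligned}
\end{equation}

\begin{lemma}\label{l:crit}
For each $J$ there is at most one critical point. The functional $Q$ has a unique minimizer $v^*=(e^*,\psi^*)$ on $\Sigma$, and it is the critical point with $J=\{1,\dots,k\}$. The minimum $\nu=Q(v^*)$ is positive if and only if $\rho(q)>0$. It equals $\gamma(q)$ if $n<4s$, and $c_0\rho(q)$ if $n=4s$. If $n\le4s$ or $\rho(q)=0$, then $e^*$ is a positive eigenvector of $\cG_{\gamma(q)}(q)$.
\end{lemma}
\begin{proof}
Let $n<4s$, and allow $e\in\R^J$ to have any sign. Then \eqref{crit} is the eigenvalue equation of $Q$ with respect to $\|\hat v\|_2^2$. For $0\le c<\lambda_1$ its first part says $\hat v=\sum e_jG_c(\cdot,q_j)$. Since $c\la\hat v,G(\cdot,q_j)\ra=c_0\psi(q_j)$, its second part says $(\cG_ce)_j=0$ for $j\in J$. If $J\neq\emptyset$, there is a unique $c\in[0,\lambda_1)$ at which the least eigenvalue of the $J\times J$ block of $\cG_c$ vanishes. By the Perron--Frobenius theorem, this $c$ is a simple eigenvalue of $Q$, with $e_j>0$ on $J$ and $\hat v>0$. If $J=\emptyset$ we take $c=\lambda_1$ and $\hat v=\phi_1$. By orthogonality, no other eigenvalue has a nonnegative eigenfunction. For $J=\{1,\dots,k\}$, the minimum of $Q$ on $\{\|\hat v\|_2=1\}$ is an eigenvalue in $[0,\gamma(q)]$, and so it equals $\gamma(q)$.

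Let $n\ge4s$. At a minimizer $\psi=0$. Also all $e_j>0$, since raising a vanishing component lowers $Q\ge0$ and raises $\cM$. So a minimizer is critical. If $\beta=1$, or if the $J\times J$ block of $\cG$ is singular, then \eqref{crit} forces $e$ to be the positive eigenvector of this block. In the singular case, pairing with that eigenvector first shows $c=0$. In the remaining case $c>0$, and a multiple of $(e_j^2)_{j\in J}$ is a critical point of
$$x\mapsto c_0\sum_{i,j\in J}\cG_{ij}\sqrt{x_ix_j}-\beta\sum_{j\in J}x_j^{1/\beta}.$$
This function is strictly convex on $(0,\infty)^J$, which gives uniqueness.
\end{proof}

\subsection{The quotient.}
Let $\ell_0=\cM(\Lambda,w)$. We work in the region
\begin{equation}\label{regime}
D\le K\ell_0,
\end{equation}
with $K$ fixed; constants may depend on $K$. Define $\sigma>0$ and a small $\ell>0$ by
\begin{equation}\label{sigma}
\begin{aligned}
\sigma^2&=\|u\|_2^2=\ell^2&&(n<4s),\\
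\sigma^2&=\|u\|_2^2=d_0\ell^2\log(1/\ell)&&(n=4s),\\
\sigma^2&=\sum_j\Big(\la Z_j,Z_j\ra+\frac2\beta\Big\la u-\sum_iU_i,Z_j\Big\ra\Big)=d_0\ell^{2/\beta}&&(n>4s).
\end{aligned}
\end{equation}
Set
$$\cN=\frac{2\cE}{\ell^2},\qquad F=\frac{\sigma\|f\|_2}{\ell^2},\qquad\frac{d\tau}{dt}=\frac{\ell^2}{\sigma^2}\le1.$$
A prime on a function of time denotes $d/d\tau$. To record the direction of the solution, let $\theta=u/\|u\|_2\in L^2(\Omega)$ if $n<4s$, and $\theta=(\|u\|_{L^2(B_j)}/\|u\|_2)_j\in\R^k$ if $n\ge4s$.

\begin{lemma}\label{l:quot}
In the region \eqref{regime} we have $\ell=(1+o(1))\ell_0$, $\|X\|_2=(1+o(1))\sigma$, $|\cN|\lesssim1$, $|\theta'|\lesssim F$, and
\begin{equation}\label{ode}
(\log\ell)'=-\cN+o(1+F),\qquad\cN'=-2(F^2-\cN^2)+o(1+F).
\end{equation}
In particular, on any $\tau$-interval of length at most one on which \eqref{regime} holds, $\int F^2d\tau$ and the variation of $\log\ell$ are bounded by a constant.
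\end{lemma}
\begin{proof}
If $n<4s$, then $PU_j/\Lambda_j$ and $PZ_j/\Lambda_j$ tend to $G(\cdot,q_j)$ in $L^2$. If $n=4s$, then $\|PU_j\|_2^2$ and $\|PZ_j\|_2^2$ equal $d_0\Lambda_j^2\log(1/\Lambda_j)+O(\Lambda_j^2)$. If $n>4s$, then $\la Z_j,Z_j\ra=d_0\Lambda_j^{2/\beta}$, and $z=u-\sum U_i$ is $O(D)$ in $L^2(\R^n)$. In each case $\ell=(1+o(1))\ell_0$, $\|X\|_2=(1+o(1))\sigma$ and $\|u\|_2\simeq\sigma$. Moreover
\begin{equation}\label{gram}
D=o(\sigma),\qquad\la X,PZ_j\ra=\sigma^2\big((\Lambda_j/\ell)^{2/\beta}+o(1)\big)\qquad\text{if }n\ge4s.
\end{equation}
The bounds on $\cN$ and $\theta'$ follow. We claim that
\begin{equation}\label{dsigma}
\beta\sigma\dot\sigma=-\la f,X\ra+o(\sigma\|f\|_2).
\end{equation}
For $n\le4s$ we have $\sigma\dot\sigma=-\la f,u\ra$. Since $Z-U\in L^2(\R^n)$, $\|X-u\|_2\lesssim\sum\mu_j^s=o(\sigma)$, and \eqref{dsigma} follows. For $n>4s$ we have $\frac d{dt}\la Z_j,Z_j\ra=\frac2\beta\la\partial_tU_j,Z_j\ra$, and so
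$$\beta\sigma\dot\sigma=-\sum_j\la f,Z_j\ra-\sum_{i\ne j}\la\partial_tU_i,Z_j\ra+\sum_j\la z,\partial_tZ_j\ra.$$
By \eqref{speed}, $|\partial_tU_i|+|\partial_tZ_i|\lesssim\|f\|_2\,\mu_i^{-s}U_i$. The functions $\mu_i^{-s}U_i$ are bounded and asymptotically orthogonal in $L^2(\R^n)$. Together with $D=o(\sigma)$ this proves \eqref{dsigma}.

By \eqref{sigma}, $\dot\ell/\ell=(1+o(1))\beta\dot\sigma/\sigma$. By \eqref{euler},
\begin{equation}\label{fX}
\la f,X\ra=\ell^2(\cN+o(1+F)).
\end{equation}
This gives the first equation in \eqref{ode}. The second follows from it and $\dot\cE=-\|f\|_2^2$. The last assertion follows from $\cN'\le C-F^2$ and $|\cN|\lesssim1$.
\end{proof}

\begin{lemma}\label{l:comp}
Consider a sequence of solutions and times for which \eqref{regime} holds, $D+|\xi-q|\to0$, $a=o(D)$ and $(\Lambda,w)/\ell\rightharpoonup v=(e,\psi)$. Then $v\in\Sigma$ and $\hat v\ge0$. Also $\theta\to\hat v$ if $n<4s$, and $\theta\to(e_j^{1/\beta})_j$ if $n\ge4s$. Moreover:
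\begin{itemize}
\item[(i)] $\cN\ge Q(v)+c\|w/\ell-\psi\|^2-o(1)$, with $c>0$ independent of $K$.
\item[(ii)] If $\cN'\ge-o(1+F)$, then $v$ is critical and $\cN\to Q(v)$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $u/\ell\to\hat v$ in $L^1$, and in $L^2$ if $n<4s$. With the norms computed in the previous proof, this gives the first assertions. Since $\|U_j^{p-1}\psi\|_*\to0$,
$$\cL(w/\ell,w/\ell)=\|\psi\|^2+\cL(w/\ell-\psi,w/\ell-\psi)+o(1).$$
So (i) follows from \eqref{energy}, \eqref{coer} and \eqref{worth}.

In case (ii), \eqref{ode} shows that $F$ is bounded and $F^2-\cN^2\le o(1)$. Pass to a subsequence with $\cN\to c$. By \eqref{fX},
$$\Big\|\frac{\sigma f}{\ell^2}-\cN\frac X\sigma\Big\|_2^2=F^2-\cN^2+o(1)\to0.$$
Thus $f/\ell\to c\hat v$ in $L^2$ if $n<4s$, and $f/\ell\to0$ if $n\ge4s$. By \eqref{wf}, $w/\ell$ converges strongly, to $cA^{-1}\hat v$ or to $0$ respectively. Hence $c=Q(v)$. Finally \eqref{euler} gives
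$$c_0e_j(\cG e)_j=\lim\ell^{-2}\la f,PZ_j\ra=c\lim\sigma^{-2}\la X,PZ_j\ra.$$
The last limit is $e_j\la\hat v,G(\cdot,q_j)\ra$ if $n<4s$, and $e_j^{2/\beta}$ otherwise, by \eqref{gram}. This is \eqref{crit}.
\end{proof}

\section{Prescribing the blow-up points}
In this section we prove Theorem \ref{t1}(i), and we assume its hypothesis.

\subsection{A trapping region and the initial data.}
Let $\cG^\sharp$ be the derivative of $\cG$ at $q$ in the direction $\nabla\rho(q)$. If $\rho(q)=0$, then $e^*\cdot\cG^\sharp e^*=|e^*|^2|\nabla\rho(q)|^2>0$. Choose $\eta_0>0$ so that $|e-e^*|\le2\eta_0$ implies $e_j\ge e_j^*/2$ for all $j$ and, if $\rho(q)=0$, also $e\cdot\cG^\sharp e>0$. By Lemma \ref{l:crit} there is $c_1>\nu$, not a critical value, such that $|e-e^*|\le\eta_0$ on $\Sigma\cap\{Q\le c_1\}$.

Put $\hat a_j=a_j/|\Lambda|^{1+\kappa/2}$ and consider the region
\begin{equation}\label{block}
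D+|\xi-q|\le\ve_0,\qquad D\le K\ell_0,\qquad\cN\le c_1,\qquad\max_j|\hat a_j|\le2.
\end{equation}
Choose first $K$ large and then $\ve_0$ small. Then \eqref{block} implies
\begin{equation}\label{improve}
\begin{gathered}
D\le(K-1)\ell_0,\qquad|\Lambda/\ell-e^*|\le2\eta_0,\qquad\cN\ge\nu-o(1),\\
\cN'<0\ \text{ if }\cN=c_1,\qquad\frac d{dt}|\hat a_j|>0\ \text{ if }|\hat a_j|\ge\tfrac12.
\end{gathered}
\end{equation}
The first four statements follow from Lemma \ref{l:comp} by contradiction. The last follows from \eqref{speed} and \eqref{unst}, which give $\mu_j^{2s}\frac d{dt}\hat a_j=\lambda_0\hat a_j+O(D^{\kappa/2})$. In particular $\mu_j\simeq\mu_1$ and $D\simeq|\Lambda|\simeq\ell$ in the region \eqref{block}.

Since $\psi^*\ge0$, we can fix $0\le\psi_0\in C_c^\infty(\Omega)$ so close to $\psi^*$ that $Q(e^*,\psi_0)<c_1\cM(e^*,\psi_0)^2$. Let $\mathcal C\subset\R^{nk}$ be the closed cube with center $q$ and diameter $\ve_0/2$. For $0<\ve\ll\ve_0$, $\zeta\in[-1,1]^k$ and $\xi^0\in\mathcal C$, take
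\begin{equation}\label{data}
u_0=\sum_j(1+\ve^{1+\kappa/4}\zeta_j)\,PU_{\mu_j^0,\xi_j^0}+\ve\psi_0,\qquad(\mu_j^0)^m=\ve e_j^*.
\end{equation}
This function is positive and smooth in $\Omega$, and it lies in the domain of $A$. Its parameters differ from $\mu_j^0,\xi_j^0$ by $O(\ve^{1+\kappa/4})\mu_j^0$. Using $\la Y,Z^l\ra=0$, we find that at $t=0$
\begin{equation}\label{initial}
(\Lambda,w)=\ve(e^*,\psi_0)+O(\ve^{1+\kappa/4}),\qquad a_j=\ve^{1+\kappa/4}\zeta_j\la U,Y\ra+O(\ve^2).
\end{equation}
Taking $\ve_0$ small after $\psi_0$ is fixed, the first three inequalities in \eqref{block} hold strictly at $t=0$.

\subsection{The length of the curve of parameters.}
\begin{lemma}\label{l:loj}
Let $\vartheta=\kappa/(4+\kappa)$. Suppose that the solution with data \eqref{data} satisfies \eqref{block} on $[0,t]$. Then at time $t$
\begin{equation}\label{lower}
\|f\|_2\gtrsim\mu_1^{1-s}\ell^2,
\end{equation}
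and, if $\cE>0$,
\begin{equation}\label{length}
|\dot\mu|+|\dot\xi|\lesssim-\frac d{dt}\cE^\vartheta.
\end{equation}
The constants do not depend on $\ve,\zeta,\xi^0$.
\end{lemma}
\begin{proof}
By \eqref{euler} and $\sigma\lesssim\ell^\kappa$,
\begin{equation}\label{loj1}
\cE\lesssim\ell^\kappa\|f\|_2+\ell^{2+\kappa}.
\end{equation}
If $\rho(q)>0$, then $\cE\gtrsim\ell^2$ and \eqref{lower} follows. For $\rho(q)=0$ we prove \eqref{lower} in Steps 1 and 2.

{\bf Step 1.} We claim that $\|\nabla(\chi_0u)\|_2\lesssim\mu_1^{s-1}$ for each fixed $\chi_0\in C_c^\infty(\Omega)$. This is clear if $s=1$. For $s<1$, the function $\tilde u=\chi_0u$ solves
$$\tilde u_t+(-\Delta)^s\tilde u=\chi_0u^p+[(-\Delta)^s,\chi_0]u\quad\text{in }\R^n.$$
The commutator has order $2s-1$, so the gradient of the last term is bounded in $H^{-s}$. Also $\nabla(\chi_0u^p)=pu^{p-1}\nabla\tilde u-(p-1)u^p\nabla\chi_0$, and $u^{p-1}\lesssim\mu_1^{-2s}+|w|^{p-1}$, where $|w|^{p-1}$ is small in $L^{n/2s}$. Differentiate the equation and test with $\nabla\tilde u$. This is justified by difference quotients, since $u$ is bounded on $[0,t]$ and $\tilde u(0)$ is smooth. For $y=\|\nabla\tilde u\|_2^2$, Sobolev's inequality gives
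$$\dot y+\|\nabla\tilde u\|^2\le C\mu_1^{-2s}y+C.$$
Since $\|\tilde u\|\lesssim1$, interpolation gives $y\lesssim\|\nabla\tilde u\|^{2-2s}$. By \eqref{speed}, $\tilde y=\mu_1^{2-2s}y$ then satisfies
$$\mu_1^{2s}\frac{d\tilde y}{dt}\le C(1+\tilde y)-c\,\tilde y^{\frac1{1-s}}.$$
We have $\tilde y(0)\lesssim1$, because $n+2>4s$ and so $\nabla U\in L^2$. Hence $\tilde y\lesssim1$.

{\bf Step 2.} We may assume $\|f\|_2\le\ell^2$. Take a vector field $\Xi\in C_c^\infty(\Omega;\R^n)$ equal to $\nabla_{q_j}\rho(q)$ on $B_j$. Let $g=u^p+f$, so that $c_0u=\int G(\cdot,y)g(y)\,dy$. Symmetrization gives
\begin{equation}\label{poho}
2c_0\int g\,\Xi\cdot\nabla u=\iint\mathcal K(x,y)g(x)g(y)\,dx\,dy,
\end{equation}
where
$$\mathcal K=(\Xi(x)-\Xi(y))\cdot\nabla\Gamma(x-y)-\big(\Xi(x)\cdot\nabla_x+\Xi(y)\cdot\nabla_y\big)H.$$
For the part involving $\Gamma$, one first mollifies $g$ and then uses $g\in L^2$ and $u\in H^1_{loc}(\Omega)$.

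We have $|\mathcal K|\lesssim\Gamma(x-y)$. Let $B'=\bigcup\frac12B_j$. Then $\mathcal K$ is bounded when $x$ or $y$ lies in $B'$. It is smooth on $B_i\times B_j$, and $\mathcal K(q_i,q_j)=-\cG^\sharp_{ij}$. By \eqref{grad}, $\|g-\sum U_j^p\|_1=o(\ell)$. Also $\|g1_{\Omega\setminus B'}\|_*\lesssim D^p+\ell^2=o(\ell)$. Using the Hardy--Littlewood--Sobolev inequality on $(\Omega\setminus B')^2$, we see that the right side of \eqref{poho} is
$$-c_0^2\,\Lambda\cdot\cG^\sharp\Lambda+o(\ell^2)\le-c\,\ell^2.$$
On the left side, $\int u^p\,\Xi\cdot\nabla u=-\frac1{p+1}\int u^{p+1}\operatorname{div}\Xi=O(D^{p+1})$. Therefore $\ell^2\lesssim\|f\|_2\|\Xi\cdot\nabla u\|_2$, and Step 1 gives \eqref{lower}.

{\bf Step 3.} If $\cE\ge\ell^{2+\kappa/2}$, then \eqref{loj1} gives $\|f\|_2\gtrsim\cE\ell^{-\kappa}\ge\cE^{1-\vartheta}$. If $0<\cE<\ell^{2+\kappa/2}$, then \eqref{lower} gives $\|f\|_2\gtrsim\mu_1^{1-s}\cE^{1-\vartheta}$. In both cases $\mu_1^{1-s}\|f\|_2\lesssim\cE^{\vartheta-1}\|f\|_2^2$, and \eqref{length} follows from \eqref{speed}.
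\end{proof}

\subsection{The shooting argument.}
For data \eqref{data}, let $T\in[0,\infty]$ be the first time at which $\max_j|\hat a_j|\ge1$ or $\cE\le0$.

If $T>0$, the solution exists and satisfies \eqref{block} up to time $T$. Indeed, the second and third inequalities in \eqref{block} remain strict by \eqref{improve}. By \eqref{length}, the curve $(\mu,\xi)$ has length $O(\ve^{2\vartheta})$, so the first remains strict when $\ve$ is small. By Lemma \ref{l:quot} and $d\tau/dt\le1$, the $\mu_j$ are bounded below on finite time intervals. There $u\le C+|w|$ with $\|w\|\le\ve_0$, so Lemma \ref{l:eps} excludes blow-up in finite time.

If $T=\infty$, then $(\mu,\xi)$ converges by \eqref{length}. Since $\int\|f\|_2^2\le\cE(0)$, \eqref{lower} forces $\mu\to0$. Hence $D$, $a$ and $\cE$ tend to zero. In all cases we can therefore define
$$\Phi(\zeta,\xi^0)=\Big(a(T),\ \xi(T)-q-|\Lambda(T)|^{\kappa/2}\nabla\rho(q)\Big),$$
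using limits when $T=\infty$.

The map $\Phi$ is continuous. If $\max|\hat a_j(0)|>1$, then $T=0$ for nearby data. In the other cases with $T<\infty$, \eqref{block} holds a little beyond $T$. There $\cE$ decreases strictly by \eqref{lower}, and $|\hat a_j|$ increases strictly when it is near $1$. So $T$ and $\Phi$ are continuous at such data. Suppose $T=\infty$, and take $t_1$ large. Nearby data have $T>t_1$, and $\cE(t_1)$ and $\mu(t_1)$ are small. By \eqref{length} their parameters move by at most $C\cE(t_1)^\vartheta$ on $[t_1,T]$, while $|a|\lesssim|\Lambda|$. So $\Phi$ is continuous at such data too.

On the faces $\zeta_j=\pm1$, \eqref{initial} gives $T=0$ and $\pm a_j(T)>0$. The second component of $\Phi$ tends to $\xi^0-q$ uniformly as $\ve\to0$. By the Poincar\'e--Miranda theorem, $\Phi$ has a zero when $\ve$ is small.

Suppose that $T<\infty$ at this zero. Since $a(T)=0$, we have $\cE(T)\le0$. Then \eqref{energy}, \eqref{coer} and \eqref{worth} give $\rho(\xi(T))\le C|\Lambda(T)|^\kappa$. On the other hand $\xi(T)=q+|\Lambda(T)|^{\kappa/2}\nabla\rho(q)$, so
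$$\rho(\xi(T))=\rho(q)+|\Lambda(T)|^{\kappa/2}|\nabla\rho(q)|^2+O(|\Lambda(T)|^\kappa).$$
This is a contradiction if $\rho(q)>0$, and also if $\rho(q)=0$ and $\nabla\rho(q)\ne0$. Thus $T=\infty$, $D\to0$ and $\xi\to q$. This proves Theorem \ref{t1}(i).\qed

\section{The role of positivity}
In this section $u$ is any solution bubbling at $q$, and $t$ is large. Nothing is assumed about $\rho(q)$ or about the ratios $\mu_i/\mu_j$.

\subsection{A differential inequality for each bubble.}
\begin{prop}\label{p:Psi}
There are $C^1$ functions $\Psi_j(t)$ such that, for every $\ve>0$ and all large $t$,
\begin{equation}\label{Psi}
\dot\Psi_j\ge-c_0(\cG(q)\Lambda)_j-\ve|\Lambda|-C_\ve(1+|\Psi_j|)\|f\|_2^2.
\end{equation}
If $n\ge6s$, then $\Psi_j\to-\infty$. If $n<6s$, then $\Psi_j\to0$ and $\Psi_j\gtrsim\la u,\phi_1\ra$.
\end{prop}
\begin{proof}
Fix $j$ and write $\mu,\xi,r,N$ for $\mu_j,\xi_j,r_j,N_j$. Put $\varsigma=\min\{s,m\}$ and
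$$z=u-U_j,\qquad g=\frac{PU_j}{\Lambda_j}\simeq\delta^sr^{-2m},\qquad\tilde Z=\frac{PZ_j}{\Lambda_j},\qquad I=\int_\Omega gN,\qquad S=\int_\Omega U_j^{p-1}|z|.$$
Note that $\Lambda_jI\le\int U_jN\to0$. Let $\omega=1$, $|\log\mu|$ or $\mu^{2s-m}$, according as $n<6s$, $n=6s$ or $n>6s$. Integrating powers of $r$, we find
\begin{equation}\label{omega}
\|r^\varsigma g\|_2+\|r^{2\varsigma}g\|_{p+1}+\Lambda_j\|g\|_2^2+\|g\|_*+\mu^{2\varsigma-m}\lesssim\omega.
\end{equation}
We call a quantity \emph{negligible} if, for every $\ve>0$, it is bounded in absolute value by $\ve(I+\Lambda_j)+C_\ve\omega\|f\|_2^2$ for large $t$.

{\bf Step 1. Weighted $L^1$ estimates.} With $h=U_j-PU_j$, so that $0\le h\lesssim\Lambda_j$, the equation reads
\begin{equation}\label{zrep}
z=A^{-1}(pU_j^{p-1}z+N+f)-h\quad\text{in }\R^n.
\end{equation}
Let $\mathcal Tz=c_0^{-1}\Gamma*(pU_j^{p-1}z)$. Under stereographic projection, the map $z\mapsto z/U_j$ identifies $L^1(U_j^pdx)$ with $L^1(S^n)$. It turns $\mathcal T$ into the operator whose kernel is a constant times the chordal distance to the power $2s-n$. This operator is compact on $L^1(S^n)$ and its fixed points are bounded. So they come from the kernel of $L$. By the Fredholm alternative and \eqref{orth},
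$$\int_{\R^n}U_j^p|z|\lesssim\int_{\R^n}U_j^p|z-\mathcal Tz|.$$
Insert \eqref{zrep}, and use $\Gamma-G\ge0$ and $\int U_j^p(x)(\Gamma(x-y)-G(x,y))\,dx=c_0h(y)$. The right side is then at most
$$\int_\Omega PU_j\,(N+|f|)+\int_{\R^n}h\,(U_j^p+pU_j^{p-1}|z|).$$
Dividing by $\Lambda_j$, we obtain
\begin{equation}\label{M}
M:=\Lambda_j+\int_\Omega g\,(U_j^{p-1}|z|+N+|f|)\lesssim I+\Lambda_j+S+\|g\|_2\|f\|_2.
\end{equation}

Let $2s<b<n$. By \eqref{zrep} and \eqref{proj2},
$$\int_\Omega r^{-b}|z|\lesssim\Lambda_j+\int_\Omega r^{n-b}g\,(U_j^{p-1}|z|+N+|f|).$$
We have $r^ngU_j^{p-1}\lesssim(\mu/r)^{2s}$. So where $r/\mu$ exceeds a large constant, the term containing $|z|$ is absorbed by the left side. The rest of this term is $O(\mu^{n-b}M)$. As $\mu\le r$, \eqref{M} gives
\begin{equation}\label{Jb}
\int_\Omega r^{-b}|z|\lesssim\Lambda_j+\int_\Omega r^{n-b}gN+\|r^{n-b}g\|_2\|f\|_2+\mu^{n-b}S.
\end{equation}
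First take $b=2s+\varsigma$. Since $U_j^{p-1}\lesssim\mu^\varsigma r^{-b}$ and $\|r^{-\varsigma}\|_2\lesssim1$, we get
$$S\lesssim\mu^\varsigma(I+\Lambda_j+\|f\|_2).$$
So $S$ may be dropped from \eqref{M} and \eqref{Jb}. It is also negligible, because $\mu^{2\varsigma}\lesssim\Lambda_j\omega$.

Next take $b=n-\varsigma$. Since $\|N\|_*\lesssim1$, \eqref{omega} gives $(\int r^\varsigma gN)^2\le I\int r^{2\varsigma}gN\lesssim I\omega$. Hence $\|f\|_2\int_\Omega r^{\varsigma-n}|z|$ is negligible. The derivatives of $\tilde Z$ with respect to $\mu$ and $\xi$ are $O(r^{-2m-1})$. By \eqref{speed}, $|\partial_t\tilde Z|\lesssim\|f\|_2\,r^{\varsigma-n}$. Thus $\int_\Omega z\,\partial_t\tilde Z$ is negligible.

{\bf Step 2. The core.} Fix $R$ large and let $B=B_{R\mu}(\xi)$. We claim that $I_0=\int_BgN$ is negligible. By Lemma \ref{l:bubbling}, $u\lesssim U_j$ on $2B$. So on $2B$ we have $N\lesssim\mu^{-2s}|z|$ and $gN\simeq\mu^{-2s-m}z^2$. Split the Green integral in \eqref{zrep} at $|x-y|=\eta\mu$, with $\eta$ small. For $x\in B$ and $|x-y|\ge\eta\mu$ we have $G(x,y)\le C_\eta g(y)$. Young's inequality gives
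$$\|z\|_{L^2(B)}\le C\eta^{2s}\big(\|z\|_{L^2(2B)}+\mu^{2s}\|f\|_2\big)+C_\eta\mu^{n/2}M.$$
Therefore $I_0\le C\eta^{4s}I+C\mu^{2s-m}\|f\|_2^2+C_\eta\Lambda_jM^2$. The claim follows from \eqref{M}, \eqref{omega} and $\Lambda_jI\to0$.

{\bf Step 3. The main term.} For $R$ large we have $\tilde Z\ge g/2$ in $\Omega\setminus B$. In $B_j$ this follows from \eqref{proj} and $U_j-Z_j=2(\mu/r)^2U_j$. For $x\in\Omega\setminus B_j$, the function $G(x,\cdot)$ is nonnegative and $s$-harmonic in $B_j$. By the Poisson formula, $|\nabla_yG(x,y)|\lesssim G(x,y)$ for $y\in\frac12B_j$. Since $p\int U^{p-1}Z=\int U^p=c_0$, the Green representation shows that both $g$ and $\tilde Z$ equal $(1+o(1))G(x,\xi)$, uniformly for such $x$.

Let $I_1=\int_{\Omega\setminus B}N\tilde Z$. Then $I_1\ge\frac12(I-I_0)$. Now keep only the balls $B_{R'\mu_i}(\xi_i)$, $i\ne j$, in $I_1$, and use $N\ge u^p-pU_j^{p-1}u$. On such a ball, $\int u^p=\Lambda_i(\int_{|y|<R'}U^p+o(1))$ and $\int u=o(\Lambda_i)$. As $R'$ is arbitrary,
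\begin{equation}\label{I1}
I_1\ge c_0\sum_{i\ne j}G(q_i,q_j)\Lambda_i-o(|\Lambda|).
\end{equation}
Testing the equation with $PZ_j$ gives
$$\la u_t,PZ_j\ra=\int_\Omega N\,PZ_j-\int_{\R^n}(U_j^p+pU_j^{p-1}z)(Z_j-PZ_j).$$
By \eqref{proj} and \eqref{proj2},
\begin{equation}\label{utZ}
\la u_t,\tilde Z\ra=I_1-c_0H(q_j,q_j)\Lambda_j+O(I_0+S)+o(\Lambda_j).
\end{equation}

{\bf Step 4. The function $\Psi_j$.} We have $|\partial_\mu(Z_j/\Lambda_j)|\lesssim\mu r^{-2m-2}$ and $4m+2>n$. So by scaling
$$\int_{\R^n}U_j\,\partial_\mu(Z_j/\Lambda_j)=-c_2\,\mu^{2s-m-1}$$
for a constant $c_2$. If $n>4s$, differentiating $\la U_j,Z_j/\Lambda_j\ra=\mu^{2s-m}\la U,Z\ra$ shows that
\begin{equation}\label{c2}
c_2=m\,d_0-(2s-m)\la U,Z\ra.
\end{equation}
The function $U_j\nabla_\xi Z_j$ is odd about $\xi$. Hence
$$\int_\Omega U_j\,\partial_t\tilde Z=-c_2\mu^{2s-m-1}\dot\mu+O(\Lambda_j\|f\|_2).$$
Define
$$\Psi_j=\la u,\tilde Z\ra+\frac{c_2\,\mu^{2s-m}}{2s-m},$$
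where the last term is replaced by $c_2\log\mu$ if $m=2s$, that is, if $n=6s$. By Steps 1 and 2 and \eqref{utZ}, $\dot\Psi_j$ equals $I_1-c_0H(q_j,q_j)\Lambda_j$ up to negligible terms. Since $I\le2I_1+I_0$, for every $\ve>0$ and large $t$,
\begin{equation}\label{Psi2}
\dot\Psi_j\ge(1-\ve)I_1-(c_0H(q_j,q_j)+\ve)\Lambda_j-C_\ve\omega\|f\|_2^2.
\end{equation}

By \eqref{omega}, $\int_\Omega z\tilde Z=o(\omega)$. With \eqref{c2} this gives
$$\Psi_j=\Big(\frac{m\,d_0}{2s-m}+o(1)\Big)\mu^{2s-m}\quad(n>6s),\qquad\Psi_j=(m\,d_0+o(1))\log\mu\quad(n=6s).$$
So $\Psi_j\to-\infty$ if $n\ge6s$, and $\omega\lesssim1+|\Psi_j|$ in all cases. Now \eqref{Psi} follows from \eqref{Psi2} and \eqref{I1}.

If $n<6s$, then $\Psi_j\to0$ and
$$\Psi_j=\int_{\Omega\setminus B}u\tilde Z+\mu^{2s-m}\Big(\int_{|y|<R}UZ+\frac{c_2}{2s-m}+o(1)\Big).$$
As $R\to\infty$, the sum of the first two terms in the bracket tends to $md_0/(2s-m)>0$ if $n>4s$, and to $+\infty$ if $n\le4s$. We take $R$ so large that it is positive. Since $\tilde Z\gtrsim\phi_1$ outside $B$ and $\int_Bu\lesssim\mu^{2s+m}$, we get $\Psi_j\gtrsim\la u,\phi_1\ra$.
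\end{proof}

\subsection{Two impossible regimes.}
\begin{prop}\label{p:excl}
Neither of the following can happen for a solution bubbling at $q$.
\begin{itemize}
\item[(i)] For some $e\in[0,\infty)^k$ and $\eta>0$, $\ e\cdot\cG(q)\Lambda\le-\eta|\Lambda|$ for all large $t$.
\item[(ii)] $|\Lambda|=o(D)$ as $t\to+\infty$.
\end{itemize}
\end{prop}
\begin{proof}
In case (i) let $\Psi=\sum e_j\Psi_j$. All $\Psi_j$ have the same sign, so \eqref{Psi} gives $\dot\Psi\ge-C(1+|\Psi|)\|f\|_2^2$.

In case (ii) let $\Psi=\Psi_1$. It satisfies the same inequality with the extra term $-C|\Lambda|$. By \eqref{energy} and \eqref{wf}, $\sqrt\cE\lesssim D\lesssim\|f\|_2$. Thus $D\lesssim\|f\|_2^2/\sqrt\cE$, and $\int_t^\infty|\Lambda|=o(\sqrt{\cE(t)})$.

If $n\ge6s$, Gronwall's lemma shows in both cases that $\Psi$ is bounded below. This contradicts Proposition \ref{p:Psi}. If $n<6s$, we integrate from $t$ to $\infty$ and obtain in both cases
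\begin{equation}\label{small}
\la u,\phi_1\ra\lesssim\Psi=o(\sqrt\cE).
\end{equation}
We claim that $\|f\|_2^2/\cE\to\infty$. Otherwise $\|f\|_2\lesssim\sqrt\cE\lesssim D$ along a sequence of times. By \eqref{wf}, a subsequence of $(\Lambda,w)/D$ converges strongly to some $v\neq0$. Then $u/D\to\hat v$ in $L^1$, where $\hat v\ge0$ and $\hat v\ne0$. So $\la u,\phi_1\ra\gtrsim D\gtrsim\sqrt\cE$, contrary to \eqref{small}.

Hence $\cE$ decays faster than any exponential, and by \eqref{small} so does $\la u,\phi_1\ra$. But $\la u,\phi_1\ra>0$ and $\frac d{dt}\la u,\phi_1\ra\ge-\lambda_1\la u,\phi_1\ra$. This is a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}
\subsection{Proof of Theorem \ref{t1}.}
Part (i) was proved in Section 4. If $\rho(q)<0$, the positive eigenvector $e$ of $\cG(q)$ satisfies $e\cdot\cG(q)\Lambda=\rho(q)\,e\cdot\Lambda\le-\eta|\Lambda|$ for some $\eta>0$. So (ii) follows from Proposition \ref{p:excl}(i).

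For (iii), let $\Omega$ be star-shaped about the origin. It suffices to show that $\nabla\rho(q)\ne0$ when $\rho(q)=0$. For $g\in C_c^\infty(\Omega)$ and $v=A^{-1}g$, the Pohozaev identity reads
$$-2\int_\Omega g\,(x\cdot\nabla v+mv)=C_s\int_{\partial\Omega}\Big(\frac v{\delta^s}\Big)^2x\cdot\mathbf n,$$
where $C_s>0$ and $\mathbf n$ is the outer normal. For $s<1$ it is due to Ros-Oton and Serra \cite{RS}. The operator $x\cdot\nabla_x+y\cdot\nabla_y+2m$ annihilates $\Gamma(x-y)$. So the left side equals
$$c_0^{-1}\iint g(x)g(y)\,(x\cdot\nabla_x+y\cdot\nabla_y+2m)H(x,y)\,dx\,dy.$$
Let $e$ be the positive unit eigenvector of $\cG(q)$, and let $g\ge0$ be a mollification of $\sum e_j\delta_{q_j}$. As the mollification shrinks, this expression tends to $c_0^{-1}(q\cdot\nabla\rho(q)+2m\rho(q))$. By \eqref{green}, $v\ge c\,\delta^s$ uniformly. Also $x\cdot\mathbf n\ge0$ and $\int_{\partial\Omega}x\cdot\mathbf n=n|\Omega|$. Hence $q\cdot\nabla\rho(q)+2m\rho(q)>0$, which proves (iii).\qed

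\subsection{Proof of Theorem \ref{t2}.}
The parameters of Definition \ref{def} differ from those given by \eqref{orth} by $o(\mu_j)$. So we may use the latter.

{\bf Step 1. The unstable modes.} Since $\rho(q)>0$, \eqref{energy}, \eqref{coer} and \eqref{worth} give $cD^2-C|a|^2\le\cE\le CD^2$. Let $\ve>0$, and suppose that $\max_ja_j^2\ge\ve\cE$ at a large time. Then $D\le C_\ve\max|a_j|$, so by \eqref{unst} the largest $|a_j|$ is increasing. As $\cE$ decreases, this situation persists forever, which contradicts $a\to0$. Hence $a=o(D)$ and $\cE\simeq D^2$.

{\bf Step 2. Convergence of the quotient.} By Proposition \ref{p:excl}(ii), $|\Lambda|\gtrsim D$ along a sequence of times tending to infinity. Along it $D\lesssim\ell_0$. For $n<4s$ this uses the compactness of $H^s_0\subset L^2$ and the injectivity of $v\mapsto\hat v$. So $\cN$ is bounded along this sequence.

Since $\cE\simeq D^2$, an upper bound on $\cE/\ell_0^2$ implies \eqref{regime} for some $K$. By Lemma \ref{l:comp}(ii), for each noncritical value $c$ we have $\cN'<0$ at all large times with $\cN=c$. Therefore $\cN$ remains bounded, and \eqref{regime} holds for all large $t$. There are only finitely many critical values, so $\cN$ converges. As $\ell\to0$, Lemma \ref{l:quot} shows that $\tau\to\infty$.

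{\bf Step 3. Identification of the limit.} Lemma \ref{l:comp} assigns a limiting value of $\theta$ to each $v\in\Sigma$, and this value determines $e$. Let $\Theta$ be the finite set of values assigned to critical points. By Lemma \ref{l:comp}(ii), for each $\eta>0$ there is $c>0$ such that, for large $\tau$,
$$\operatorname{dist}(\theta,\Theta)\ge\eta\quad\Longrightarrow\quad\cN'\le-c(1+F).$$
So $\theta$ comes within $\eta$ of $\Theta$ at arbitrarily large times. Since $|\theta'|\lesssim F$, each passage from distance $\eta$ to distance $2\eta$ lowers $\cN$ by a fixed amount. As $\cN$ converges, there are no such passages at late times. Hence $\theta$ converges to a point of $\Theta$, and $\Lambda/\ell\to e$ for some critical point $(e,\psi)$.

By Proposition \ref{p:excl}(ii), $e\ne0$. If $e_i=0$ for some $i$, then $(\cG(q)e)_i<0$, and so $(\cG(q)\Lambda)_i\le-c|\Lambda|$ for large $t$. Proposition \ref{p:excl}(i) excludes this. By Lemma \ref{l:crit}, $e=e^*$. Applying Lemma \ref{l:comp}(ii) along a sequence with $\cN'\to0$, we find $\lim\cN=\nu$. Then Lemma \ref{l:comp}(i) and the uniqueness of the minimizer give
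\begin{equation}\label{strong}
(\Lambda,w)/\ell\to(e^*,\psi^*)\quad\text{strongly in }\R^k\times H_0^s(\Omega).
\end{equation}

{\bf Step 4. The rates.} By Lemma \ref{l:quot},
\begin{equation}\label{logell}
\log\ell(\tau+h)-\log\ell(\tau)=-\nu h+o(1)\quad\text{uniformly for }0\le h\le1.
\end{equation}
In particular $\log(1/\ell)\sim\nu\tau$. Recall that $dt/d\tau=\sigma^2/\ell^2$.

If $n<4s$, then $t\sim\tau$ and $\nu=\gamma(q)$, which gives (c). If $n=4s$, then $dt/d\tau=d_0\log(1/\ell)$, so $t\sim d_0\nu\tau^2/2$. With $\nu=c_0\rho(q)$ this gives (b). The statement on the direction of $\Lambda$ follows from \eqref{strong} and Lemma \ref{l:crit}. If $n>4s$, then $dt/d\tau=d_0\ell^{-(n-4s)/m}$, and \eqref{logell} gives
$$t\sim\frac{m\,d_0}{(n-4s)\nu}\,\ell^{-\frac{n-4s}m}.$$
Since $\mu_j^m\sim e_j^*\ell$, part (a) follows from \eqref{crit}. The uniqueness of $b$ follows from Lemma \ref{l:crit} by scaling.

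{\bf Step 5. The profile.} Let $r=\min_jr_j$ and $\bar U=\sum U_j$, so that $\bar U\simeq\ell r^{-2m}\gtrsim\ell$ in $\Omega$. Let $S^*(t)$ be the supremum of $u/\bar U$ on $\Omega\times[t-1,t]$. Fix a small $\eta>0$. Given $(x,t)$, write $r=r(x,t)$ and $h=\eta r^{2s}$. By \eqref{rslow}, \eqref{strong} and \eqref{logell}, the quantities $r_j(x,\cdot)$, $\Lambda_j$ and $\ell$ change on $[t-h,t]$ by factors $1+O(\eta)+o(1)$. Hence
$$W(x,t-h)=W(x,t)+(O(\eta)+o(1))\bar U(x,t).$$
By Lemma \ref{l:bubbling}, $u^p\lesssim r^{-2s}S^*(t)\bar U(x,t)$ on $B_{r/2}(x)\times[t-h,t]$. By \eqref{grad}, $\|u^p\|_1\lesssim\ell$. Duhamel's formula and \eqref{heat} give
$$u(x,t)=\big[\exp(-hA)u(t-h)\big](x)+O\big(\eta(1+S^*(t))\big)\bar U(x,t).$$
At time $t-h$ we split $u=W+\ell\psi^*+(w-\ell\psi^*)$ and treat the three parts in turn.
\begin{itemize}
\item Since $AW=\sum U_j^p$, the estimate just used for $u^p$ shows that $W-\exp(-hA)W$ is $O(\eta)\bar U$ at $x$.
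\item If $n\ge4s$, then $\psi^*=0$. If $n<4s$, then $A\psi^*\in L^2$, so $\psi^*$ is bounded and $|\psi^*-\exp(-hA)\psi^*|\lesssim h^{1-\frac n{4s}}$.
\item By \eqref{strong} and \eqref{heat}, the third part contributes $o(\ell)h^{-\frac m{2s}}$, which is $o(1)\bar U$ for fixed $\eta$.
\end{itemize}
Altogether,
$$|u-W-\ell\psi^*|\le\big(C\eta S^*(t)+\ve(\eta)+o(1)\big)\bar U,\qquad\text{where }\ve(\eta)\to0\text{ as }\eta\to0.$$
Taking $C\eta\le\frac12$ shows that $S^*$ is bounded. Letting $t\to\infty$ and then $\eta\to0$, we get $u=W+\ell\psi^*+o(1)\bar U$. Finally, $\psi^*=\sum e_j^*(H-H_{\gamma(q)})(\cdot,q_j)$ by the proof of Lemma \ref{l:crit}. With \eqref{proj} and \eqref{strong} this gives \eqref{profile}.\qed

\end{document}
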